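\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\def\OPT{\textsf{OPT}}
\def\pos{\textsf{pos}}
\newcommand{\Ex}{\mathbb{E}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{On the approximability of the stable matching problem with ties of any given sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maximum cardinality stable matchings when men have ties of size at most $p$ and women have ties of size at most $q$. Chiang and Pashkovich proved the approximation factor $4/3$ for $p=q=2$, and this was later extended to $(3L-2)/(2L-1)$ with $L=\max\{p,q\}$. We give a single polynomial time algorithm whose factor, for all $p$ and $q$, is the integrality gap of the natural linear program, and we prove that every smaller factor is UGC-hard. The algorithm improves the known factor whenever $2\le p<q$. For ties of size two on one side and arbitrary ties on the other side, the factor drops from $3/2$ to $1+1/(4-2\ln 2)<1.3826$. For $3\le p<q\le\infty$ it is $3/2-1/(4p)$. The hardness result also shows that the known factors $(3L-2)/(2L-1)$, $1+1/e$ and $3/2$ for bounded, one-sided and arbitrary ties are optimal under the Unique Games Conjecture.
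\end{abstract}

\section{Introduction}

An instance of the stable matching problem with ties is a bipartite graph $G=(A\cup B,E)$ in which every node ranks its neighbors by a weak order. The nodes of $A$ are called men, the nodes of $B$ are called women, and the indifference classes of the orders are called \emph{ties}. An edge \emph{blocks} a matching if each of its ends is unmatched or strictly prefers the other end to its partner. A matching is \emph{stable} if no edge blocks it. For $p,q\in\{1,2,\ldots,\infty\}$, a \emph{$(p,q)$-instance} is one in which the ties of men have size at most $p$ and the ties of women have size at most $q$.

A stable matching can always be found in polynomial time~\cite{GS}, but finding one of maximum cardinality is $\mathcal{NP}$-hard~\cite{Manlove}. For arbitrary ties the best known approximation factor is $3/2$~\cite{Kiraly,McDermid,Paluch}. For $(2,2)$-instances, Chiang and Pashkovich~\cite{CP} showed that an algorithm of Huang and Kavitha~\cite{HK} has factor $4/3$. Koenemann, Pashkovich and Tofigzade~\cite{KPT} extended this to $(3L-2)/(2L-1)$ for $(L,L)$-instances. For one-sided ties, Lam and Plaxton obtained $1+(1-1/q)^q$ on $(1,q)$-instances~\cite{LPbounded} and $1+1/e$ on $(1,\infty)$-instances~\cite{LPsoda}. As far as we know, for $2\le p<q$ nothing better than the factor for $(q,q)$-instances was available.

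Under the Unique Games Conjecture (UGC)~\cite{Khot}, the factors $4/3$ for $(2,2)$-instances and $5/4$ for $(1,2)$-instances cannot be improved~\cite{Yanagisawa}. We know of no stronger lower bounds for larger bounded ties or for one-sided ties. For arbitrary ties, Dudycz, Manurangsi and Marcinkowski~\cite{DMM} showed that $3/2$ is optimal under either of two stronger variants of the UGC.

\subsection*{Our Contribution}

We determine the approximability of the problem for all tie sizes, assuming the UGC for the lower bounds. Let $\gamma(p,q)$ be the integrality gap on $(p,q)$-instances of the linear program~\eqref{eq:lp} below. We give an algorithm, independent of $p$ and $q$, with approximation factor $\gamma(p,q)$ (Theorem~\ref{thm:main}). We then show that every smaller factor is UGC-hard on $(p,q)$-instances (Theorem~\ref{thm:hard}). The function $\gamma$ is symmetric, and its values are as follows.

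\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c|c}
tie sizes & earlier factor & earlier UGC bound & $\gamma(p,q)$\\ \hline
$p=2$, $q=\infty$ & $\frac32$ & $\frac43$ & $1+\frac1{4-2\ln2}$\\
$p=2<q<\infty$ & $\frac32-\frac1{4q-2}\ge1.4$ & $\frac43$ & in $[1.375,\,1.3826]$\\
$3\le p<q\le\infty$ & $\frac32-\frac1{4q-2}$ & $\frac43$ & $\frac32-\frac1{4p}$\\ \hline
$2\le p=q\le\infty$ & $\frac32-\frac1{4p-2}$ & $\frac43$ & $\frac32-\frac1{4p-2}$\\
$p=1<q\le\infty$ & $1+(1-\frac1q)^q$ & $\frac54$ & $1+(1-\frac1q)^q$
\end{tabular}
\end{center}

Entries at $\infty$ are limits. The value of $\gamma$ in the last row is the result of~\cite{LPsoda,LPbounded}; the other values are proved in Section~\ref{sec:analysis}. In the first three rows our algorithm strictly improves the earlier factor. In particular, short ties on just one side suffice to beat $3/2$. In the last two rows, which contain the factor $4/3$ of~\cite{CP}, we match the earlier factor and show that it is optimal. In the second row the algorithm is optimal as well, but we do not have a closed formula for its factor.

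Our algorithmic results are unconditional. A proof of the UGC has recently been announced~\cite{UGT}. We do not rely on it, but with it all our lower bounds become $\mathcal{NP}$-hardness results.

The algorithm combines priorities guided by a linear program, as in~\cite{IMY,LPsoda}, with parallel copies of edges, as in~\cite{CKY,Yokoi}. The Appendix explains in more detail which ideas come from earlier work.

\section{Algorithm}\label{sec:algorithm}

Let $E(v)$ be the set of edges at a node $v$. We regard the preferences of $v$ as an order on $E(v)$, and write $f>_v e$ for strict preference and $f\ge_v e$ for weak preference.

\subsubsection*{The linear program}
For $x\in\mathbb{R}^E$ and $e\in E(v)$, let
\[
\ell_v(e):=\sum_{f>_v e}x_f\,,\qquad r_v(e):=\sum_{f\ge_v e}x_f\,,\qquad |x|:=\sum_{f\in E}x_f\,.
\]
Thus the ties of $v$ occupy consecutive intervals $[\ell_v(e),r_v(e)]$, starting at $0$. We call $x(F):=\sum_{f\in F}x_f$ the \emph{mass} of $F\subseteq E$. The algorithm first computes an optimal rational solution $x$ of the standard relaxation
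\begin{equation}\label{eq:lp}
\begin{aligned}
\max\ |x|\quad\text{subject to}\quad & x(E(v))\le1 &&(v\in A\cup B),\\
& r_a(e)+r_b(e)-x_e\ge1 &&(e=(a,b)\in E),\\
& x\ge0\,.
\end{aligned}
\end{equation}
The incidence vector of a stable matching is feasible. Hence $|\OPT|\le|x|$, where $\OPT$ denotes a maximum cardinality stable matching. The \emph{integrality gap} $\gamma(p,q)$ is the supremum of $|x|/|\OPT|$ over all $(p,q)$-instances with at least one edge.

\subsubsection*{Copies of edges}
Let $0=c_0<\dots<c_m=1$ be the distinct values among $0$, $1$, $\ell_a(e)$ and $1-\ell_b(e)$, where $e=(a,b)$ ranges over $E$. Put $S:=|B|+1$ and $\pos(c_i):=iS$. We replace every edge $e=(a,b)$ by parallel copies $(e,k)$, $k=0,\ldots,mS$. The \emph{grade} of $(e,k)$ is
\[
\max\{k,\pos(\ell_a(e))\}\ \text{ for }a\,,\qquad \min\{k,\pos(1-\ell_b(e))\}\ \text{ for }b\,.
\]
Men prefer copies of smaller grade, and women prefer copies of larger grade. Copies of equal grade are compared by the original preferences, and the remaining ties are broken arbitrarily.

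\subsubsection*{The output matching}
We run the algorithm of Gale and Shapley on this multigraph with strict preferences, the men proposing along copies. It returns a matching $\widehat M$ that is blocked by no copy. The output $M$ is the set of edges that have a copy in $\widehat M$.

For a matched node $v$, let $k_v$ be the grade for $v$ of its copy in $\widehat M$. Put $k_a:=mS$ for an unmatched man $a$ and $k_b:=0$ for an unmatched woman $b$.

\begin{theorem}\label{thm:stable}
The algorithm runs in polynomial time, and $M$ is stable in $G$.
\end{theorem}

\begin{proof}
There are $O(|E|^2|B|)$ copies, which gives the running time. Suppose that $e=(a,b)$ blocks $M$. If $a$ is matched by $f$, then $\ell_a(f)\ge r_a(e)\ge\ell_a(e)$. If $b$ is matched by $g$, then $\ell_b(g)\ge r_b(e)\ge\ell_b(e)$. If both are matched, then~\eqref{eq:lp} gives $\ell_a(f)\ge1-\ell_b(g)$. Hence
\[
k_a\ge\pos(\ell_a(e))\,,\qquad k_b\le\pos(1-\ell_b(e))\,,\qquad k_a\ge k_b\,,
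\]
where each inequality that involves an unmatched node is trivial. So $(e,k_a)$ has grade $k_a$ for $a$ and grade at least $k_b$ for $b$. Equal grades are compared by the original preferences, so this copy blocks $\widehat M$, a contradiction.
\end{proof}

\section{Tight Analysis}\label{sec:analysis}

\subsection{Levels, Low Edges}

The next lemma contains all that the analysis needs to know about the algorithm.

\begin{lemma}\label{lem:levels}
There are \emph{levels} $\theta_v\in[0,1]$, $v\in A\cup B$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Unmatched men have level $1$, unmatched women have level $0$, and $\theta_a\ge\theta_b$ for all $(a,b)\in M$.
\item Every edge $e=(a,b)$ satisfies $\ell_a(e)\ge\theta_a$ or $\ell_b(e)\ge1-\theta_b$ or $\theta_a\le\theta_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $S>|B|$, for each $i=0,\ldots,m-1$ there is an integer $g_i$ with $iS\le g_i<(i+1)S$ that differs from $k_b$ for all $b\in B$. Let $\varphi(k):=c_j$, where $j=|\{i:g_i<k\}|$. Then $\varphi$ is nondecreasing, $\varphi(\pos(c_i))=c_i$ for all $i$, and $\varphi(k_b+1)=\varphi(k_b)$ for all $b\in B$. Put $\theta_v:=\varphi(k_v)$.

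If $((a,b),k)\in\widehat M$, then $k_a\ge k\ge k_b$, and (i) follows. Every edge $e=(a,b)$ satisfies
\[
k_a\le\pos(\ell_a(e))\quad\text{or}\quad k_b\ge\pos(1-\ell_b(e))\quad\text{or}\quad k_a\le k_b+1\,,
\]
since otherwise $(e,k_b+1)$ blocks $\widehat M$. Applying $\varphi$ gives (ii).
\end{proof}

Let $H$ be obtained from $G$ by deleting all edges with $x_e=0$. This enlarges no tie, keeps $x$ feasible, and does not change $\ell$ and $r$ on the remaining edges. The matching $M$ need not be contained in $H$.

Put $t_a:=\theta_a$ for $a\in A$ and $t_b:=1-\theta_b$ for $b\in B$. An edge $e$ of $H$ is \emph{low at} its end $v$ if $\ell_v(e)\ge t_v$. An edge of $H$ that is low at neither end is \emph{open}. The low edges at $v$ form a final segment of the list of $v$, consisting of whole ties. Let $A^*$ and $B^*$ be the sets of men and women at which some edge is low.

\begin{remark}\label{rem:low}
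If $v\in A^*\cup B^*$, then $t_v<1$, and the edges at $v$ that are not low at $v$ have mass at least $t_v$. If $(a,b)$ is open, then $0<\theta_a\le\theta_b<1$, and so $a$ and $b$ are matched by $M$.
\end{remark}

\begin{proof}
For a best low edge $e$ at $v$, the mass in question is $\ell_v(e)$, and $t_v\le\ell_v(e)\le1-x_e<1$. For an open edge $(a,b)$ we have $t_a,t_b>0$, and Lemma~\ref{lem:levels}(ii) gives $\theta_a\le\theta_b$.
\end{proof}

For $\tau\in(0,1]$, define
\[
C_\tau:=\{a\in A:\theta_a<\tau\}\cup\{b\in B:\theta_b\ge\tau\}\,.
\]
By Lemma~\ref{lem:levels}(i), this set contains no unmatched node and at most one end of each edge of $M$. Hence
\begin{equation}\label{eq:cover}
|C_\tau|\le|M|\,.
\end{equation}

\subsection{The Output and the Integrality Gap}

We now add edges in such a way that $x$ stays feasible and no tie grows, while every stable matching is essentially covered by one of the sets $C_\tau$.

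\begin{lemma}\label{lem:gap}
If $G$ is a $(p,q)$-instance, then $|x|\le\gamma(p,q)\,|M|$.
\end{lemma}

\begin{proof}
Take $n$ disjoint copies of $H$, each with the same $x$ and the same levels. Join a man of $A^*$ and a woman of $B^*$ by a \emph{cross edge} whenever they lie in different copies and his level is at least hers. Every node ranks its cross edges strictly, above its low edges and below its other edges. A man ranks them by nonincreasing level of the woman, and a woman ranks them arbitrarily. The result is a $(p,q)$-instance.

Give all cross edges the value $0$. By Remark~\ref{rem:low}, a cross edge $e=(a,b)$ has $r_a(e)+r_b(e)\ge\theta_a+1-\theta_b\ge1$. So we have a feasible solution of value $n|x|$.

Let $M'$ be a stable matching of the new instance. Call a woman \emph{unhappy} if $M'$ matches her by an edge that is low at her. If there are unhappy women, let $\beta$ be one of minimum level and let $\tau:=\theta_\beta$; then $\tau>0$ by Remark~\ref{rem:low}. Otherwise let $\tau:=1$.

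Consider $(a,b)\in M'$ such that $\theta_a\ge\tau$ and $a$ is not in the copy of $\beta$. We claim that $\theta_b\ge\tau$. If $a\in A^*$, then $\tau\le\theta_a<1$, so $\beta$ exists and $(a,\beta)$ is a cross edge. Since $\beta$ prefers $a$ to her partner, $a$ weakly prefers $b$ to $\beta$. Thus $(a,b)$ is a cross edge with $\theta_b\ge\tau$, or an edge of $H$ that is not low at $a$. If $a\notin A^*$, the second alternative holds trivially. In the second alternative, either $b$ is unhappy, so that $\theta_b\ge\tau$, or the edge is open, so that $\theta_b\ge\theta_a\ge\tau$. This proves the claim.

So the copies of $C_\tau$ cover all but at most $|A|$ edges of $M'$, and $|M'|\le n|M|+|A|$ by~\eqref{eq:cover}. Therefore $n|x|\le\gamma(p,q)(n|M|+|A|)$, and we let $n\to\infty$.
\end{proof}

\subsection{Values of the Integrality Gap}

Since $M$ is stable, any bound on $|x|/|M|$ that holds for all $(p,q)$-instances is a bound on $\gamma(p,q)$. Let $z_v$ be the maximum of $t_v$ and the mass of the edges at $v$ that are not low at $v$. By Remark~\ref{rem:low}, the low edges at $v$ have mass at most $1-z_v$. Unmatched nodes have $z_v=1$. Writing $X$ for the mass of all open edges, we get
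\begin{equation}\label{eq:basic}
|x|\le X+\sum_{(a,b)\in M}(2-z_a-z_b)\,.
\end{equation}

\subsubsection{Ties Bounded on Both Sides}

We first recover the factors of~\cite{CP} and~\cite{KPT}, now measured against the linear program.

\begin{lemma}\label{lem:both}
If all ties have size at most $L$, then $|x|\le\frac{3L-2}{2L-1}|M|$.
\end{lemma}

\begin{proof}
Let $Z$ be the sum of $z_v$ over the matched nodes. Both ends of an open edge are matched, so $X\le Z/2$. An open edge $e=(a,b)$ has $t_a+t_b\le1$, and hence
\[
x_e\le(r_a(e)-t_a)+(r_b(e)-t_b)\,.
\]
A term $r_v(e)-t_v$ here is at most $z_v-t_v$. It is positive only if $\ell_v(e)<t_v<r_v(e)$, which happens for at most one tie of $v$. Since $t_a+t_b\ge1$ on $M$, summing over the open edges gives $X\le L(Z-|M|)$. Therefore
\[
X\le\frac{2L-2}{2L-1}\cdot\frac Z2+\frac{L(Z-|M|)}{2L-1}=Z-\frac{L}{2L-1}|M|\,,
\]
and~\eqref{eq:basic} finishes the proof.
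\end{proof}

\subsubsection{Ties Bounded on One Side}

Now let the ties of men have size at most $p$, where $2\le p<\infty$, and let the ties of women be arbitrary. Put $s:=1-1/p$ and define
\[
\begin{array}{lll}
p=2:&\mu(\theta):=\dfrac1{2-\ln2}\,,&\Phi(\theta):=-\ln(1-\theta)\,;\\[3mm]
p\ge3:&\mu(\theta):=\begin{cases}1-s\theta&\text{if }\theta\le3/4\\0&\text{otherwise}\end{cases}\,,\quad&\Phi(\theta):=\dfrac{\theta}{1-s\theta}\,.
\end{array}
\]
In both cases $\mu:[0,1]\to[0,1]$ is nonincreasing, and $\Phi$ is increasing with $\Phi(0)=0$. Let $\kappa(\theta):=(1-\theta)\mu(\theta)$. The \emph{load} of a man $a$ is
\[
Y_a:=\sum_{e\text{ open at }a}\frac{x_e}{\max\{1-\theta_a,\ 1-r_a(e)+x_e\}}\,.
\]
The next lemma removes the women from~\eqref{eq:basic}.

\begin{lemma}\label{lem:charge}
$\displaystyle|x|\le|M|+\sum_{a\text{ matched}}\bigl(1-z_a+\kappa(\theta_a)(Y_a-1)\bigr)$.
\end{lemma}

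\begin{proof}
Let $b$ be a matched woman, let $\theta'$ be the level of her partner, and let $X_b\le z_b$ be the mass of the open edges at $b$. Since $\theta'\ge\theta_b$, we have $\kappa(\theta')\le1-\theta'\le z_b$. Hence
\begin{equation}\label{eq:woman}
X_b\le z_b-\kappa(\theta')+\sum_{e\text{ open at }b}x_e\frac{\kappa(\theta')}{z_b}\,.
\end{equation}
Indeed, for $z_b>0$ this says that $(z_b-X_b)(1-\kappa(\theta')/z_b)\ge0$, and for $z_b=0$ the sum is empty and both sides vanish.

Let $e=(a,b)$ be open and put $y:=1-r_a(e)+x_e>0$. By~\eqref{eq:lp} we have $z_b\ge r_b(e)\ge y$. Since $\theta_a\le\theta_b\le\theta'$,
\[
\frac{\kappa(\theta')}{z_b}\le\mu(\theta')\min\Bigl\{1,\frac{1-\theta'}y\Bigr\}\le\mu(\theta_a)\min\Bigl\{1,\frac{1-\theta_a}y\Bigr\}=\frac{\kappa(\theta_a)}{\max\{1-\theta_a,y\}}\,.
\]
Summing~\eqref{eq:woman} over the matched women now gives
\[
X\le\sum_{(a,b)\in M}\bigl(z_b+\kappa(\theta_a)(Y_a-1)\bigr)\,,
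\]
which we substitute into~\eqref{eq:basic}.
\end{proof}

\begin{lemma}\label{lem:load}
If a man $a$ has level $\theta$ and $\kappa(\theta)>0$, then $Y_a\le\Phi(\theta)+(z_a-\theta)/\kappa(\theta)$.
\end{lemma}

\begin{proof}
Note that $\theta<1$, and that $\theta\le3/4$ if $p\ge3$. Consider a tie of $a$ that is not low. It occupies an interval $[\ell,r]$ with $\ell<\theta$ and $r\le z_a\le1$. The function $\xi\mapsto\xi/\max\{1-\theta,1-r+\xi\}$ vanishes at $0$ and is concave, being a minimum of two concave functions. The tie has at most $p$ edges, so by Jensen's inequality it contributes to $Y_a$ at most
\[
\psi(r):=\frac{r-\ell}{\max\{1-\theta,\ 1-\ell-s(r-\ell)\}}\,.
\]
We show that
\begin{align}
\psi(r)&\le\Phi(r)-\Phi(\ell)&&\text{for }\ell\le r\le\theta\,,\label{eq:below}\\
\psi(r)&\le\Phi(\theta)-\Phi(\ell)+(r-\theta)/\kappa(\theta)&&\text{for }\theta\le r\le1\,.\label{eq:across}
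\end{align}
The intervals are consecutive and only the last one can extend beyond $\theta$. So these bounds telescope to the statement of the lemma.

For $p=2$, inequality~\eqref{eq:below} says that the midpoint rule underestimates the integral of the convex function $1/(1-\xi)$ over $[\ell,r]$. For $p\ge3$, we have $\Phi(r)-\Phi(\ell)=(r-\ell)/((1-sr)(1-s\ell))$ and
\[
1-\ell-s(r-\ell)-(1-sr)(1-s\ell)=\ell\,(2s-1-s^2r)\ge0\,,
\]
because $(2s-1)/s^2=1-1/(p-1)^2\ge3/4\ge r$. This proves~\eqref{eq:below}.

For~\eqref{eq:across}, put $\Delta:=\theta-\ell$ and $r_0:=\ell+\Delta/s$. The function $\psi$ is convex on $[\theta,r_0]$, and beyond $r_0$ it is affine with slope $1/(1-\theta)\le1/\kappa(\theta)$. The right side of~\eqref{eq:across} is affine in $r$, and the inequality holds at $r=\theta$ by~\eqref{eq:below}. So it suffices to check it at $r=r_0$. If $r_0>1$, we may check it at $r=1$ instead.

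For $p\ge3$, the right side at $r_0$ is at least
\[
\frac{\Delta}{1-s\theta}+\frac{\Delta(1-s)}{s(1-\theta)(1-s\theta)}=\frac{\Delta}{s(1-\theta)}=\psi(r_0)\,.
\]
For $p=2$, put $u:=\Delta/(1-\theta)$, so that $\Phi(\theta)-\Phi(\ell)=\ln(1+u)$. If $u\le1$, the inequality at $r_0$ reads $2u\le\ln(1+u)+(2-\ln2)u$, and it holds by concavity of the logarithm. If $u>1$, then $r_0>1$, and the inequality at $r=1$ reads $2\le\ln(1+u)+2-\ln2$, which is true.
\end{proof}

\begin{corollary}\label{cor:one}
We have $|x|\le\bigl(1+\frac1{4-2\ln2}\bigr)|M|$ for $p=2$, and $|x|\le\bigl(\frac32-\frac1{4p}\bigr)|M|$ for $p\ge3$.
\end{corollary}

\begin{proof}
Consider the summand in Lemma~\ref{lem:charge} for a man of level $\theta$. If $\kappa(\theta)=0$, it is at most $1-\theta\le1/4$, which is smaller than both bounds below. Otherwise, by Lemma~\ref{lem:load}, it is at most $1-\theta+\kappa(\theta)(\Phi(\theta)-1)$. For $p\ge3$ this expression equals
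\[
(1+s)\,\theta(1-\theta)\le\frac{1+s}4=\frac12-\frac1{4p}\,.
\]
For $p=2$, with $u:=2(1-\theta)$, it equals
\[
\frac{u(1-\ln u)}{4-2\ln2}\le\frac1{4-2\ln2}\,.\qedhere
\]
\end{proof}

Exchanging men and women shows that $\gamma$ is symmetric. Theorem~\ref{thm:stable}, Lemma~\ref{lem:gap}, Lemma~\ref{lem:both} and Corollary~\ref{cor:one} now give our main theorem.

\begin{theorem}\label{thm:main}
For all $p,q\in\{1,2,\ldots,\infty\}$ and every $(p,q)$-instance, the algorithm finds in polynomial time a stable matching $M$ with
\[
|\OPT|\le|x|\le\gamma(p,q)\,|M|\,.
\]
Moreover, $\gamma(L,L)\le\frac{3L-2}{2L-1}$ for finite $L$, and for every $q\le\infty$,
\[
\gamma(2,q)\le1+\frac1{4-2\ln2}\,,\qquad\gamma(p,q)\le\frac32-\frac1{4p}\quad(3\le p<\infty)\,.
\]
\end{theorem}

Three examples supply the lower bounds on $\gamma$ in the table. Each starts from a \emph{core}, by which we mean an instance with $n$ men and $n$ women together with a feasible solution $x$ that has mass at least $1/2$ at every node. We append all missing edges between these men and women to the ends of the lists, in strict order and with value $0$. Then we give every core node $v$ a new private neighbor, ranked last, by an edge of value $1-x(E(v))$. The resulting solution is feasible and has value $2n-|x|$. Every stable matching matches the core perfectly within itself, since otherwise some core man and core woman block. So the integrality gap is at least $2-|x|/n$.

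\begin{example}[the bound is due to~\cite{IMY}]
Take $K_{L,L}$, where each list is a single tie and each edge has value $1/(2L-1)$. This gives $\gamma(L,L)\ge(3L-2)/(2L-1)$. It follows that $\gamma(\infty,\infty)=\sup_L\gamma(L,L)=3/2$.
\end{example}

\begin{example}
Let $p\ge2$. Take two disjoint complete bipartite graphs in which each list is a single tie. The first has $p+1$ men, $p$ women and edge values $1/(2p)$. The second has $p-1$ men, $p$ women and edge values $1/(2p-2)$. Every edge constraint in~\eqref{eq:lp} holds with equality. Here $n=2p$ and $|x|=p+1/2$, so $\gamma(p,q)\ge3/2-1/(4p)$ for all $q>p$.
\end{example}

\begin{example}
Let $k\ge1$, $n_0:=(2k)!$ and $h:=\sum_{i=k+1}^{2k}1/i<1$. Take $n_0$ men with strict lists of length $k$, formed as follows. For each $j=1,\ldots,k$, partition these men into groups of size $2k-j+1$. For each group create a woman who is indifferent between its members and is their $j$-th choice. These edges have value $1/(2k)$, and $hn_0$ women are created. Add $(1-h)n_0$ further men, each indifferent between two new women, with edge values $1/2$. Again every edge constraint holds with equality. Here $n=(2-h)n_0$ and $|x|=n-n_0/2$, so the gap is at least $1+1/(4-2h)$. Letting $k\to\infty$ gives $\gamma(2,\infty)\ge1+1/(4-2\ln2)$.
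\end{example}

\section{Hardness of Approximation}\label{sec:hard}

Fix a $(p,q)$-instance $G$, together with $x$, $M$, $H$ and the levels from Section~\ref{sec:analysis}. We turn these data, which have constant size, into a reduction whose gap is arbitrarily close to $|x|/|M|$. The construction follows Lemma~\ref{lem:gap}, but the cross edges are now placed along random walks in a unique game. We write $[n]:=\{1,\ldots,n\}$. All expectations and inner products refer to uniform distributions.

\subsection{Unique Games, Influences}

A \emph{unique game} is a $Q$-regular multigraph on a vertex set $W$ with a permutation $\pi_\omega$ of $[R]$ on each arc $\omega$. Opposite arcs carry inverse permutations, and loops carry the identity. A labeling $\lambda:W\to[R]$ \emph{satisfies} an arc $\omega$ from $w$ to $w'$ if $\pi_\omega(\lambda(w))=\lambda(w')$. The \emph{value} of the game is the largest fraction of arcs satisfied by a labeling. The UGC states that for every $\zeta>0$ there is an $R$ for which it is $\mathcal{NP}$-hard to distinguish value at least $1-\zeta$ from value at most $\zeta$.\footnote{Regularity is no restriction. Given a game with $m$ edges, replace each vertex $u$ by $\deg u$ clones. For each edge $uv$, join every clone of $u$ to every clone of $v$ by $\lfloor Q/(\deg u\deg v)\rfloor$ copies of it, and then fill the degrees up to $Q$ with loops. Labeling each vertex like a random one of its clones shows that the value changes by $O(m^2/Q)$.}

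Let $P$ be the transition matrix of the random walk on $W$; it is symmetric. For a walk $\omega$, let $\pi_\omega$ be the composition of the permutations along it. For a vector $y$ indexed by $[R]$, define $y^\omega$ by $(y^\omega)_{\pi_\omega(i)}:=y_i$.

Fix $\delta\in(0,1/2)$. Choose an integer $N\ge1/\delta$ such that $Nx$ is integral, and let $\Omega:=\{0,1,\ldots,N\}$. Let $T$ be the Markov operator on $\Omega$ that picks $\xi\in\Omega$ uniformly and applies the transposition of $0$ and $\xi$ (the identity if $\xi=0$). It is symmetric and irreducible and has a positive diagonal. So its nontrivial eigenvalues have modulus smaller than $1$. Note that $T$ never moves a nonzero element to a different nonzero element.

For $g:\Omega^R\to[0,1]$, the \emph{low-degree influence} $I_i^{\le d}(g)$ is the sum of the squared Fourier coefficients of $g$ that involve coordinate $i$ and have degree at most $d$. It is convex in $g$ and at most $1$, and $\sum_iI_i^{\le d}(g)\le d$. We use the following special case of a theorem of Dinur, Mossel and Regev, which rests on the invariance principle of~\cite{MOO}.

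\begin{lemma}[{\cite[Theorem 3.1]{DMR}}]\label{lem:dmr}
There are $\eta\in(0,1)$ and $d\in\mathbb{N}$, depending only on $T$ and $\delta$, such that the following holds for all $R$. If $f,g:\Omega^R\to[0,1]$ satisfy $\Ex f\ge\delta$, $\Ex g\ge\delta$ and $I_i^{\le d}(g)<\eta$ for all $i$, then $\langle f,T^{\otimes R}g\rangle\ge\eta$.
\end{lemma}

Taking for $f$ the indicator of the set $\{T^{\otimes R}g<\eta\}$, we see that every such $g$ satisfies
\begin{equation}\label{eq:hit}
\Pr_y\bigl[(T^{\otimes R}g)(y)<\eta\bigr]<\delta\,.
\end{equation}

Write $B^*=\{b_1,\ldots,b_J\}$ in order of nonincreasing level. Put $\tau_j:=\theta_{b_j}$ and $\tau_0:=1$, so that $\tau_0\ge\tau_1\ge\dots\ge\tau_J>0$. Choose integers $D$ and $K$ and then $\zeta>0$ such that
\[
(1-\eta)^D\le\delta\,,\qquad K\ge\frac{25D^2}{\delta^4}\,,\qquad JKD\,2^{JK}\zeta\le\delta\,,\qquad\zeta<\frac{\delta\eta^3}{18d^2}\,.
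\]
Finally, let $R$ be given by the UGC for this $\zeta$. All these parameters are constants. We divide $[JK]$ into the \emph{blocks} $\{(j-1)K+1,\ldots,jK\}$, $j\in[J]$.

\subsection{The Instance}

Given a unique game, we build an instance $\mathcal{G}$ as follows.

\subsubsection*{Symbols}
Each man $a$ of $H$ goes through his edges from best to worst and hands out the symbols $1,2,\ldots,N$ in this order, giving $Nx_e$ symbols to the edge $e$. Each woman does the same in the order $N,N-1,\ldots,1$. Some symbols may remain unused. Let $S_v(e)$ be the set of symbols that $v$ gives to $e$. Let $U_v(e)\subseteq[N]$ be the set of symbols that $v$ leaves unused or gives to edges strictly worse than $e$. For $e=(a,b)$, the constraint in~\eqref{eq:lp} says that
\[
|U_a(e)|+|U_b(e)|=N(2-r_a(e)-r_b(e))\le N-Nx_e\,.
\]
So there is a permutation $\rho_e$ of $\Omega$ with
\begin{equation}\label{eq:rho}
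\rho_e(0)=0\,,\qquad\rho_e(S_a(e))=S_b(e)\,,\qquad\rho_e(U_a(e))\cap U_b(e)=\varnothing\,.
\end{equation}
We apply $\rho_e$ to vectors coordinatewise.

\subsubsection*{Seeds and probes}
Number the arcs leaving each vertex of $W$ by $[Q]$. A \emph{seed} $\sigma$ consists of a sequence in $[Q]^{2^k}$ and a vector $\xi\in\Omega^R$ for each pair $(k,i)\in[JK]\times[D]$. Let $\Sigma$ be the set of seeds. A \emph{site} is a triple $(w,y,\sigma)\in W\times\Omega^R\times\Sigma$. The number $\Lambda$ of sites is polynomial in the size of the game.

The \emph{probe} $(w_{k,i},y_{k,i})$ of a site $(w,y,\sigma)$ is defined by the entry $(k,i)$ of $\sigma$. The sequence describes a walk $\omega$ of length $2^k$ from $w$, and $w_{k,i}$ is the end of this walk. Applying to each coordinate $y_n$ the transposition of $0$ and $\xi_n$ gives a vector $\tilde y$, and $y_{k,i}:=\tilde y^{\,\omega}$. We call $k$ the \emph{scale} of the probe. For fixed $(w,y)$ and a random seed, the probes are independent.

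\subsubsection*{Nodes and edges}
The instance $\mathcal{G}$ has a node $(v,w,y,\sigma)$ for each $v\in A\cup B$ and each site. It has two kinds of edges.
\begin{itemize}
\item \emph{Main edges.} For each edge $e=(a,b)$ of $H$ and each site, we join $(a,w,y,\sigma)$ to $(b,w,\rho_e(y),\sigma)$. Every copy of a node $v$ has exactly one main edge for each edge of $H$ at $v$. The main edges inherit from $H$ the preferences and the terms \emph{low} and \emph{open}.
\item \emph{Cross edges.} A man $(a,w,y,\sigma)$ with $a\in A^*$ goes through the pairs $(k,i)$ in lexicographic order. If $k$ is in block $j$ and $\tau_j\le\theta_a$, he is joined to all women $(b_j,w_{k,i},y_{k,i},\sigma')$ with $\sigma'\ne\sigma$ to whom he is not yet joined. He ranks his cross edges strictly in the order of their creation, earlier ones being better. Women rank their cross edges in any strict order.
\end{itemize}
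Every node puts its cross edges above its low main edges and below its other main edges. Main edges preserve the seed and cross edges change it, so there are no parallel edges. Cross edges are tied with nothing, so $\mathcal{G}$ is a $(p,q)$-instance.

\subsection{Games of Large Value}

The following remark is well known; compare~\cite{RVV}.

\begin{remark}\label{rem:add}
Adding a node to an instance does not decrease the maximum cardinality of a stable matching.
\end{remark}

\begin{proof}
By symmetry, suppose that a man is added, and start from a stable matching of the old instance. All blocking edges contain one and the same unmatched man. If there are any, match him by a best one. Afterwards only the former partner of that woman, if she had one, can be in blocking edges, and we repeat. In each step one woman strictly gains, no woman loses, and the cardinality does not decrease. So the process ends with a stable matching that is at least as large.
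\end{proof}

\begin{lemma}\label{lem:complete}
If the game has value at least $1-\zeta$, then $\mathcal{G}$ has a stable matching of cardinality at least $(1-\delta)^2|x|\Lambda$.
\end{lemma}

\begin{proof}
Let $\lambda$ be an optimal labeling, and call $y_{\lambda(w)}$ the \emph{symbol} of the node $(v,w,y,\sigma)$. Call $(w,\sigma)$ \emph{clean} if $\lambda$ satisfies all arcs of all the walks from $w$ described by $\sigma$. Each step of a random walk from a random vertex uses a uniformly distributed arc. So the fraction of clean pairs is at least $1-JKD\,2^{JK}\zeta\ge1-\delta$.

Keep only the nodes that have a clean pair $(w,\sigma)$ and a nonzero symbol. The two ends of a main edge are either both kept or both deleted. For each edge $e=(a,b)$ of $H$, select those of its remaining main edges in which the symbol of the man is in $S_a(e)$. By~\eqref{eq:rho}, these are exactly the ones in which the symbol of the woman is in $S_b(e)$. Hence the selected edges form a matching, and its cardinality is at least $(1-\delta)\frac N{N+1}|x|\Lambda\ge(1-\delta)^2|x|\Lambda$. By Remark~\ref{rem:add}, it suffices to show that it is stable on the remaining nodes.

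If a main edge for $e=(a,b)$ blocks, then its ends have symbols in $U_a(e)$ and $U_b(e)$. This contradicts~\eqref{eq:rho}.

Suppose that a cross edge between copies of $a\in A^*$ and $b\in B^*$ blocks. By construction, $\theta_b\le\theta_a$. The walk of the corresponding probe is satisfied by $\lambda$, and both symbols are nonzero. So both ends have the same symbol $n$. Each end is unmatched or matched by an edge that is low at it. By Remark~\ref{rem:low} and the orders in which symbols were handed out, this means that $n>N\theta_a$ and $n\le N-N(1-\theta_b)=N\theta_b$, a contradiction.
\end{proof}

\subsection{Games of Small Value}

For a family of functions $f_w:\Omega^R\to[0,1]$, $w\in W$, define $f^{(n)}_w(y):=\Ex_\omega f_{w'}(y^\omega)$, where $\omega$ is a random walk of length $n$ from $w$ and $w'$ is its end. The next lemma is the usual decoding of influences, as in~\cite{KKMO}.

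\begin{lemma}\label{lem:decode}
Let the game have value at most $\zeta$, and let $n\ge1$. Then the fraction of vertices $w$ with $\max_iI_i^{\le d}(f^{(n)}_w)\ge\eta$ is at most $\delta$.
\end{lemma}

\begin{proof}
Give each $w$ the list of all $i$ with $I_i^{\le d}(f^{(n)}_w)\ge\eta$ or $I_i^{\le d}(f^{(n-1)}_w)\ge\eta/2$. A list has at most $3d/\eta$ entries. Suppose that $I_i^{\le d}(f^{(n)}_w)\ge\eta$. By convexity, the average of $I^{\le d}_{\pi_\omega(i)}(f^{(n-1)}_{w'})$ over the arcs $\omega=(w,w')$ leaving $w$ is at least $\eta$. So $\pi_\omega(i)$ is on the list of $w'$ for at least an $\eta/2$ fraction of these arcs. Label each vertex by a random entry of its list, or arbitrarily if the list is empty. If the lemma failed, the expected fraction of satisfied arcs would be at least $\delta\cdot\frac\eta2\cdot(\frac\eta{3d})^2>\zeta$.
\end{proof}

In Lemma~\ref{lem:gap}, one threshold $\tau$ served the whole instance. The game need not be an expander, so here different regions of $W$ may need different thresholds. The next lemma provides regions that short walks rarely leave.

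\begin{lemma}\label{lem:region}
For every $F:W\to[0,1]$ and every block, there are a scale $k^*$ in this block and a set $W'\subseteq W$ such that
\begin{enumerate}[label=(\roman*)]
\item $P^{2^{k^*}}F\ge\delta$ on $W'$;
\item $\Ex[F\cdot\mathbf 1_{W\setminus W'}]\le2\delta$;
\item $\sum_{k=1}^{k^*}\Pr[w\in W',\ w_k\notin W']\le\delta/D$, where $w$ is a random vertex and $w_k$ is the end of a random walk of length $2^k$ from $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $F$ in an orthonormal eigenbasis of $P$. Let $\widehat F_i$ be the coefficients, and let $\nu_i\in[0,1]$ be the moduli of the eigenvalues. Since $n(1-\nu)\nu^{n}\le1-\nu^n$ for $\nu\in[0,1]$, we have
\[
\mathcal E_k:=\sum_i\widehat F_i^2\,2^k(1-\nu_i)\,\nu_i^{2^{k+1}}\le\sum_i\widehat F_i^2\bigl(\nu_i^{2^k}-\nu_i^{2^{k+1}}\bigr)\,.
\]
Thus $\sum_{k\ge1}\mathcal E_k\le\Ex F^2\le1$, and the block contains a scale $k^*$ with $\mathcal E_{k^*}\le1/K$.

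Let $h:=P^{2^{k^*}}F$. All walk lengths are even, and $1-\nu^n\le n(1-\nu)$. So for $1\le k\le k^*$,
\[
\Ex\bigl(h(w)-h(w_k)\bigr)^2=2\sum_i\widehat F_i^2\,\nu_i^{2^{k^*+1}}\bigl(1-\nu_i^{2^k}\bigr)\le2^{k-k^*+1}\mathcal E_{k^*}\,.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{k=1}^{k^*}\Ex|h(w)-h(w_k)|\le\frac{\sqrt{2/K}}{1-1/\sqrt2}\le\frac5{\sqrt K}\le\frac{\delta^2}D\,.
\]
Let $W':=\{w:h(w)\ge c\}$ with $c$ uniform in $[\delta,2\delta]$. Two vertices $w,w'$ are separated with probability at most $|h(w)-h(w')|/\delta$. So (iii) holds for some $c$, which we fix. Property (i) is clear.

For (ii), let $F':=F\cdot\mathbf 1_{W\setminus W'}$. Since $0\le F'\le F$ and $h<2\delta$ outside $W'$,
\[
(\Ex F')^2\le\|P^{2^{k^*-1}}F'\|^2=\langle F',P^{2^{k^*}}F'\rangle\le\langle F',h\rangle\le2\delta\,\Ex F'\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sound}
If the game has value at most $\zeta$, then every stable matching $M'$ of $\mathcal{G}$ satisfies $|M'|\le\bigl(|M|+(4|A|+3)J\delta\bigr)\Lambda$.
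\end{lemma}

\begin{proof}
Call a woman of $\mathcal{G}$ \emph{unhappy} if $M'$ matches her by a main edge that is low at her. For $j\in[J]$, let $f_{j,w}(y):=1$ if $(b_j,w,y,\sigma)$ is unhappy for at least two seeds $\sigma$, and let $f_{j,w}(y):=0$ otherwise. Apply Lemma~\ref{lem:region} to $F_j(w):=\Ex_yf_{j,w}(y)$ and block $j$, and call the resulting scale and set $k_j$ and $W_j$. We first set aside two small sets of nodes, and then cover the rest of $M'$.

\smallskip
\emph{Stray women.} An unhappy woman $(b_j,w,y,\sigma)$ is \emph{stray} if $w\notin W_j$. Fix $j$. By Lemma~\ref{lem:region}(ii), at most $2\delta\Lambda$ stray copies of $b_j$ have $f_{j,w}(y)=1$. At most $\Lambda/|\Sigma|\le\delta\Lambda$ of them have $f_{j,w}(y)=0$. So there are at most $3J\delta\Lambda$ stray women.

\smallskip
\emph{Bad sites.} A site $(w,y,\sigma)$ is \emph{bad} if there is a $j$ with $w\in W_j$ for which one of the following holds:
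\begin{enumerate}[label=(\alph*)]
\item $w_{k,i}\notin W_j$ for some $k\le k_j$ and some $i\in[D]$;
\item every probe $(w',y')$ of scale $k_j$ has $f_{j,w'}(y')=0$.
\end{enumerate}
Fix $j$ and take a random site. By Lemma~\ref{lem:region}(iii), the probability that $w\in W_j$ and (a) holds is at most $\delta$. For (b), let $g_w:=f_{j,w}^{(n)}$ with $n=2^{k_j}$. Given $(w,y)$, each of the $D$ probes of scale $k_j$ independently has $f_{j,w'}(y')=1$ with probability $(T^{\otimes R}g_w)(y)$. For $w\in W_j$ we have $\Ex g_w=(P^nF_j)(w)\ge\delta$. By Lemma~\ref{lem:decode} and~\eqref{eq:hit}, the probability that $w\in W_j$ and $(T^{\otimes R}g_w)(y)<\eta$ is at most $2\delta$. So the probability that $w\in W_j$ and (b) holds is at most $2\delta+(1-\eta)^D\le3\delta$. In total, at most $4J\delta|A|\Lambda$ men have a bad site.

\smallskip
\emph{The cover.} Let $j(w)$ be the largest $j$ with $w\in W_j$, and let $j(w):=0$ if there is none. Define
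\[
\mathcal C:=\{(v,w,y,\sigma):v\in C_{\tau_{j(w)}}\}\,.
\]
By~\eqref{eq:cover}, $|\mathcal C|\le|M|\Lambda$. Consider an edge of $M'$ between a man $\alpha=(a,w,y,\sigma)$ whose site is not bad and a woman $\beta=(b,w',y',\sigma')$ who is not stray. It remains to show that $\alpha\in\mathcal C$ or $\beta\in\mathcal C$. Let $j:=j(w)$, and assume that $\alpha\notin\mathcal C$, that is, $\theta_a\ge\tau_j$. We claim that one of the following is true:
\begin{enumerate}[label=\roman*.]
\item $j\ge1$, and $(\alpha,\beta)$ is a cross edge created by a probe of scale at most $k_j$.
\item $(\alpha,\beta)$ is a main edge that is not low at $\alpha$.
\end{enumerate}
If $a\notin A^*$, then Case~ii holds trivially. If $a\in A^*$, then $\tau_j\le\theta_a<1$, so $j\ge1$ and $w\in W_j$. Since (b) fails, some probe of scale $k_j$ points to two unhappy copies of $b_j$. One of them has a seed other than $\sigma$, and so she is joined to $\alpha$ by a cross edge. She prefers $\alpha$ to her partner. By stability, $\alpha$ weakly prefers $\beta$ to her, and the claim follows from the order of his list.

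In Case~i, we have $b=b_{j'}$ for some $j'\le j$. Since (a) fails, $w'\in W_j$, and so $j(w')\ge j$. Hence $\theta_b\ge\tau_j\ge\tau_{j(w')}$, and $\beta\in\mathcal C$.

In Case~ii, we have $w'=w$. If the edge is open, then $\theta_b\ge\theta_a\ge\tau_j$. Otherwise $\beta$ is unhappy, and $b=b_{j'}$ for some $j'$. She is not stray, so $w\in W_{j'}$. Thus $j'\le j$, and again $\theta_b\ge\tau_j$. In both situations $\beta\in\mathcal C$.
\end{proof}

\begin{theorem}\label{thm:hard}
Assume the UGC. For all $p,q\in\{1,2,\ldots,\infty\}$ and every constant $c$ with $1\le c<\gamma(p,q)$, it is $\mathcal{NP}$-hard to approximate the maximum cardinality of a stable matching in $(p,q)$-instances within the factor $c$.
\end{theorem}

\begin{proof}
Choose the $(p,q)$-instance $G$ so that $|x|>c\,|\OPT|\ge c\,|M|$. Then choose $\delta$ so small that $(1-\delta)^2|x|>c\,(|M|+(4|A|+3)J\delta)$. The instance $\mathcal{G}$ can be built in polynomial time. By Lemma~\ref{lem:complete} and Lemma~\ref{lem:sound}, a $c$-approximation for $\mathcal{G}$ distinguishes games of value at least $1-\zeta$ from games of value at most $\zeta$.
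\end{proof}

\begin{thebibliography}{99}

\bibitem{CP} R.~Chiang and K.~Pashkovich. On the approximability of the stable matching problem with ties of size two. arXiv:1808.04510, 2018.

\bibitem{CKY} G.~Cs\'aji, T.~Kir\'aly, and Y.~Yokoi. A simple 1.5-approximation algorithm for a wide range of maximum-size stable matching problems. \emph{Mathematics of Operations Research}, 2025.

\bibitem{DMR} I.~Dinur, E.~Mossel, and O.~Regev. Conditional hardness for approximate coloring. \emph{SIAM Journal on Computing}, 39, 2009. Numbering as in arXiv:cs/0504062.

\bibitem{DMM} S.~Dudycz, P.~Manurangsi, and J.~Marcinkowski. Tight inapproximability of minimum maximal matching on bipartite graphs and related problems. In \emph{WAOA 2021}, LNCS 12982, pages 48--64.

\bibitem{FT} S.~Fujishige and A.~Tamura. A two-sided discrete-concave market with possibly bounded side payments: an approach by discrete convex analysis. \emph{Mathematics of Operations Research}, 32, 2007.

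\bibitem{GS} D.~Gale and L.~S. Shapley. College admissions and the stability of marriage. \emph{American Mathematical Monthly}, 69, 1962.

\bibitem{HIMY} C.-C. Huang, K.~Iwama, S.~Miyazaki, and H.~Yanagisawa. A tight approximation bound for the stable marriage problem with restricted ties. In \emph{APPROX/RANDOM 2015}, pages 361--380.

\bibitem{HK} C.-C. Huang and T.~Kavitha. Improved approximation algorithms for two variants of the stable marriage problem with ties. \emph{Mathematical Programming}, 154, 2015.

\bibitem{IMY} K.~Iwama, S.~Miyazaki, and H.~Yanagisawa. A 25/17-approximation algorithm for the stable marriage problem with one-sided ties. \emph{Algorithmica}, 68, 2014.

\bibitem{Khot} S.~Khot. On the power of unique 2-prover 1-round games. In \emph{STOC 2002}, pages 767--775.

\bibitem{KKMO} S.~Khot, G.~Kindler, E.~Mossel, and R.~O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? \emph{SIAM Journal on Computing}, 37, 2007.

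\bibitem{Kiraly} Z.~Kir\'aly. Linear time local approximation algorithm for maximum stable marriage. \emph{Algorithms}, 6, 2013.

\bibitem{KPT} J.~Koenemann, K.~Pashkovich, and N.~Tofigzade. Approximating stable matchings with ties of bounded size. arXiv:2005.05228, 2020.

\bibitem{KMTV} A.~Kumar, R.~Manokaran, M.~Tulsiani, and N.~K. Vishnoi. On LP-based approximability for strict CSPs. In \emph{SODA 2011}.

\bibitem{LPsoda} C.-K. Lam and C.~G. Plaxton. A $(1+1/e)$-approximation algorithm for maximum stable matching with one-sided ties and incomplete lists. In \emph{SODA 2019}.

\bibitem{LPbounded} C.-K. Lam and C.~G. Plaxton. Maximum stable matching with one-sided ties of bounded length. \emph{Theory of Computing Systems}, 66, 2022.

\bibitem{Manlove} D.~F. Manlove, R.~W. Irving, K.~Iwama, S.~Miyazaki, and Y.~Morita. Hard variants of stable marriage. \emph{Theoretical Computer Science}, 276, 2002.

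\bibitem{McDermid} E.~McDermid. A 3/2-approximation algorithm for general stable marriage. In \emph{ICALP 2009}, pages 689--700.

\bibitem{MOO} E.~Mossel, R.~O'Donnell, and K.~Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. \emph{Annals of Mathematics}, 171, 2010.

\bibitem{UGT} OpenAI. The Unique Games Theorem. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{Paluch} K.~Paluch. Faster and simpler approximation of stable matchings. \emph{Algorithms}, 7, 2014.

\bibitem{Rag} P.~Raghavendra. Optimal algorithms and inapproximability results for every CSP? In \emph{STOC 2008}.

\bibitem{RVV} A.~E. Roth and J.~H. Vande Vate. Random paths to stability in two-sided matching. \emph{Econometrica}, 58, 1990.

\bibitem{Yanagisawa} H.~Yanagisawa. \emph{Approximation algorithms for stable marriage problems}. PhD thesis, Kyoto University, 2007.

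\bibitem{Yokoi} Y.~Yokoi. An approximation algorithm for maximum stable matching with ties and constraints. arXiv:2107.03076, 2021.

\end{thebibliography}

\section*{Appendix}

\subsection*{Comparison with Related Works}

\subsubsection*{Algorithm}
In~\cite{CP,HK,KPT}, each man has as many proposals as the largest permitted tie has members, so the guarantee is governed by $\max\{p,q\}$. Those algorithms are combinatorial, whereas ours has to solve a linear program. The closest predecessor of our algorithm is that of Lam and Plaxton~\cite{LPsoda,LPbounded} for one-sided ties. Building on the promotions of Kir\'aly~\cite{Kiraly} and on~\cite{IMY}, they let a solution of~\eqref{eq:lp} govern numerical priorities of the men. Our grades apply this idea to both sides at once. Encoding priorities by parallel edges and then running the algorithm of Gale and Shapley is the method of~\cite{CKY,Yokoi}. The conditions in Lemma~\ref{lem:levels} resemble pairwise stability in markets with bounded side payments~\cite{FT}.

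\subsubsection*{Analysis}
The charging schemes in~\cite{CP,HK,KPT} compare the output with an optimal matching along alternating paths. We compare it with the fractional solution through the levels. In~\cite{KPT,LPsoda,LPbounded}, a factor is computed and then seen to agree with a lower bound on the integrality gap from~\cite{IMY}. Lemma~\ref{lem:gap} proves such an agreement without computing either number. Our examples follow the pattern of the gap instances in~\cite{IMY}, namely a complete core with private last choices.

\subsubsection*{Hardness}
The bounds of~\cite{Yanagisawa} come from vertex cover. The bound $3/2$ of~\cite{DMM} comes from minimum maximal matching in bipartite graphs, a connection made in~\cite{HIMY}, and it assumes hardness together with an expansion property. Turning an integrality gap into UGC-hardness is a known paradigm for constraint satisfaction problems~\cite{KMTV,Rag}, and our use of long codes and influences is standard~\cite{DMR,KKMO}. The difficulty specific to stable matchings is that an edge added to express a constraint can also be used by the matching, and may then join regions of the game that behave differently. We handle this by making men prefer cross edges that come from shorter walks. Together with Lemma~\ref{lem:region}, this takes the place of an expansion assumption.

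\end{document}
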